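\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\fm}{f_{\max}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{On the number of sum-free sets in abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Green and Ruzsa [Israel Journal of Mathematics, 2005] proved that an abelian group $G$ of order $n$ has $2^{\mu(G)+o(n)}$ sum-free subsets, where $\mu(G)$ is the size of a largest one. An asymptotic formula for the number itself has been available only when $n$ is prime or has a small prime factor congruent to $2$ modulo $3$. We prove such a formula for every finite abelian group, which completes the solution of the Cameron--Erd\H{o}s problem in this setting. In particular, the error term $o(n)$ can be replaced by $(1/2+o(1))(\log_2 n)^2$, and the constant $1/2$ is best possible. We also describe the structure of a typical sum-free set.
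\end{abstract}

\maketitle

\section{Introduction}
A subset of an abelian group is \emph{sum-free} if it contains no \emph{Schur triple}, that is, no elements $x,y,z$ (repetitions allowed) with $x+y=z$. Cameron and Erd\H{o}s~\cite{CE1,CE2} asked how many subsets of $\{1,\dots,n\}$ are sum-free, and how many of these are maximal under inclusion. Both questions now have sharp answers. The first number is asymptotic to a constant times $2^{n/2}$, by work of Green~\cite{GCE} and Sapozhenko~\cite{Sap1}. The second is asymptotic to a constant times $2^{n/4}$, by work of Balogh, Liu, Sharifzadeh and Treglown~\cite{BLST2}. The constants depend only on $n$ modulo $4$.

For finite abelian groups, sharp answers to either question have been confined to special families. Throughout, $G$ is an abelian group of order $n\geq 2$ and exponent $m$. We write $f(G)$ and $\fm(G)$ for its numbers of sum-free and of maximal sum-free subsets, and $\mu(G)$ for the maximum size of a sum-free subset. Hassler and Treglown~\cite{HT} found the asymptotics of $\fm(\Z_2^k)$ and $\fm(\Z_3^k)$ by combining containers with structure theorems for large sum-free sets. Starting from the same plan, we find the asymptotics of $f(G)$ for all $G$.

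If $n$ has a prime factor congruent to $2$ modulo $3$, and $p$ is the least one, then $G$ is \emph{type I$(p)$}. The remaining groups are \emph{type II} if $3\mid n$ and \emph{type III} if not. Diananda and Yap~\cite{DY} (types I and II) and Green and Ruzsa~\cite{GR} (type III) showed that
\begin{equation}\label{mu}
\mu(G)=\frac n3+\frac n{3p},\qquad \mu(G)=\frac n3,\qquad \mu(G)=\frac n3-\frac n{3m}
\end{equation}
in the three respective cases. In particular $\mu(G)\geq 2n/7$.

Determining $f(G)$ is Question 1.2 of Green and Ruzsa~\cite{GR}. Trivially $f(G)\geq 2^{\mu(G)}$, and they proved that $f(G)\leq 2^{\mu(G)+O(n/(\log n)^{1/45})}$. Balasubramanian and Prakash~\cite{BP} replaced $1/45$ by $1/27$. The asymptotics of $f(G)$ were found for even $n$ by Lev, {\L}uczak and Schoen~\cite{LLS} and by Sapozhenko~\cite{Sap2}, for type I$(p)$ groups with $p$ fixed in~\cite{GR} (see~\cite{ABMS} for a refinement), and for prime $n$ by Sapozhenko~\cite{Sap3}. As far as we know, all other cases have remained open.

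Type III groups present a particular difficulty. Green and Ruzsa observed that $f(G)/2^{\mu(G)}$ is at least $2^{\Omega(\log^2 n)}$ for $G=\Z_7^k$. For type III groups of fixed exponent, Balasubramanian, Prakash and Ramana~\cite{BPR} bounded this ratio above by $2^{O_m(n^{2/3}(\log n)^{4/3})}$, and they remarked that an asymptotic formula seems hard to obtain even for $\Z_7^k$.

Our first theorem gives the order of magnitude of $f(G)$ for every $G$, and gives the asymptotics unless $G$ has a cyclic subgroup of bounded index. Let $N_q$ be the number of elements of order $q$ in $G$, and set
$$
\Phi(h):=\sum_{j\geq 0}\frac{h^j}{j!}\,2^{-j(j+1)/2},\qquad
W(G):=\begin{cases}
N_2 & \text{if $G$ is type I$(2)$,}\\
N_p/2 & \text{if $G$ is type I$(p)$, $p\geq 5$,}\\
\sum_{3\mid q}N_q & \text{if $G$ is type II,}\\
N_m\,\Phi(n/m) & \text{if $G$ is type III.}
\end{cases}
$$

\begin{theorem}\label{explicit}
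Every finite abelian group $G$ satisfies $f(G)=\Theta\big(W(G)\,2^{\mu(G)}\big)$, with absolute implied constants. Moreover, as $n/m\to\infty$,
$$f(G)=(1+o(1))\,W(G)\,2^{\mu(G)}.$$
\end{theorem}

For example, $f(\Z_7^k)=(1+o(1))\,n\,\Phi(n/7)\,2^{2n/7}$. Since $\log_2\Phi(h)=(1/2+o(1))(\log_2h)^2$, the theorem shows that
$$f(G)\leq 2^{\mu(G)+(1/2+o(1))(\log_2 n)^2}$$
for all $G$, with equality for type III groups of exponent $n^{o(1)}$.

When $n/m$ is bounded, constants resembling those of the integer problem appear. To define them, let $H$ be a finite abelian group, $u\in H$ and $d\geq0$. Let $g_d(H,u)$ be the number of pairs $(X,Y)$ of subsets of $\{0,\dots,d\}\times H\subseteq\Z\times H$ such that
$$(X\cup Y)\cap(\{0\}\times H)\neq\emptyset\qquad\text{and}\qquad (d,u)\notin X+Y+(X\cup Y).$$
By a \emph{character} we mean a homomorphism $\chi:G\to\R/\Z$. Suppose that $\chi\neq0$ has order $q$ and kernel $H$. Put $h:=|H|$, let $r\in\{0,1,2\}$ be the residue of $q$ modulo $3$, and pick $v\in G$ with $\chi(v)=1/q$. Define
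\begin{equation}\label{cdef}
c_\chi:=2^{(2r/3-1)h}+\sum_{d\geq0,\ d\equiv r\ (\mathrm{mod}\ 3)}g_d(H,qv)\,2^{-(4d/3+1)h}.
\end{equation}
We will see that this series converges geometrically, that it does not depend on the choice of $v$, and that $c_\chi=c_{-\chi}$.

\begin{theorem}\label{general}
As $n\to\infty$, uniformly over all abelian groups $G$ of order $n$,
$$f(G)=(1+o(1))\,2^{n/3}\sum_{\{\chi,-\chi\}}c_\chi ,$$
where the sum has one term for each set $\{\chi,-\chi\}$ of non-zero characters.
\end{theorem}

For prime $n$ all the $c_\chi$ equal one constant, which depends only on $n$ modulo $3$, and we recover the result of~\cite{Sap3}.

The proofs also explain the factor $W(G)$. For $\chi\neq0$ let $B_\chi:=\chi^{-1}\big([1/3,2/3)\big)$. This set is sum-free.

\begin{theorem}\label{typical}
As $n/m\to\infty$, all but $o(f(G))$ of the sum-free sets $A\subseteq G$ have the following form.
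\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $G$ is type I or II, then $A\subseteq B_\chi$ for some $\chi$ with $|B_\chi|=\mu(G)$.
\item If $G$ is type III and $m=3\ell+1$, then there are a character $\chi$ of order $m$ and a set $X\subseteq\chi^{-1}(\ell/m)$ of size $(1+o(1))\log_2(n/m)$ such that $A$ is the union of $X$ and a subset of $B_\chi\setminus(X+X)$.
\end{enumerate}
\end{theorem}

There are three steps in the argument. First, containers and a stability theorem show that almost every sum-free set is mapped into $(1/4,3/4)$ by some character. Second, we classify such sets by how far their image extends beyond $(1/3,2/3)$. The saving from a small extension is invisible to containers in $G$, so we transfer each class to a smaller group in which the saving is exponential in the order, and apply containers there. Third, in type III groups one class has no saving at all. Its size is a weighted count of sets with a given sumset, a connection already made in~\cite{BPR}, and we evaluate this count asymptotically.

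Section~\ref{sec:use} contains our tools, including the stability theorem, and Section~\ref{sec:sumset} evaluates the weighted count. Theorem~\ref{general} is proved in Section~\ref{sec:general}, and Theorems~\ref{explicit} and~\ref{typical} are deduced in Section~\ref{sec:explicit}. Section~\ref{sec:con} discusses some questions that remain.

\section{Useful results}\label{sec:use}

\subsection{Notation and sumsets}
Logarithms are to base $2$, and all implied constants are absolute. The characters of $G$ form a group isomorphic to $G$, so $N_q$ of them have order $q$. For $E\subseteq G$ we write $\widehat E(\chi):=\frac1n\sum_{x\in E}e^{2\pi \mathrm{i}\chi(x)}$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer.

Whenever a character $\chi\neq0$ is under discussion, $q$, $H$, $h=n/q$, $r$ and $v$ are as in the introduction. We call $H_i:=\chi^{-1}(i/q)$ the \emph{$i$th layer}, and set $U_\chi:=\chi^{-1}\big((1/4,3/4)\big)$. Counting layers gives
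\begin{equation}\label{Bsize}
|B_\chi|=n/3+\sigma_rh\leq\mu(G),\qquad\text{where }(\sigma_0,\sigma_1,\sigma_2):=(0,-1/3,1/3).
\end{equation}

We need standard special cases of the theorems of Kneser and Pl\"unnecke (see~\cite{TV}).

\begin{lemma}\label{kneser}
Let $X$ be a non-empty subset of a finite abelian group, with $|X+X|=K|X|$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $K<3/2$ then $X+X$ is a coset of a subgroup.
\item $|X+X+X|\leq K^3|X|$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{fourfifths}
Let $n$ be odd and let $\chi$ have order $3$. If a sum-free set $A$ meets both $H_1$ and $H_2$, then $|A\cap(H_1\cup H_2)|\leq 4h/5$.
\end{lemma}

\begin{proof}
Write $A_i:=A\cap H_i$ and assume by symmetry that $|A_1|\geq|A_2|$. We have $A_1+A_1\subseteq H_2\setminus A_2$. If $A_1+A_1$ is a coset, then it is a coset of a proper subgroup of $H$, so $|A_2|\leq|A_1|\leq h/3$. Otherwise Lemma~\ref{kneser}(i) gives $\frac54(|A_1|+|A_2|)\leq\frac32|A_1|+|A_2|\leq h$.
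\end{proof}

\subsection{Containers and link graphs}
The next statement combines the container theorem of Green and Ruzsa~\cite[Proposition 2.1]{GR} with Green's removal lemma~\cite[Theorem 1.5]{Greg}, as in~\cite{HT,LS}.

\begin{lemma}[\cite{Greg,GR}]\label{containers}
There is a family of $2^{o(n)}$ subsets of $G$, called containers, such that every sum-free set lies in a container, and every container has the form $B\cup C$ with $B$ sum-free and $|C|\leq o(n)$. The $o(n)$ terms depend only on $n$.
\end{lemma}

To count inside a container we use a maximal matching in the link graph (in the sense of~\cite{BLST2,HT}) of a set $S$ on $B$.

\begin{lemma}\label{link}
Let $B,S\subseteq G$ be sum-free. There is a set $B'\subseteq B$ such that $B'\cup S$ is sum-free and the number of $I\subseteq B$ with $I\cup S$ sum-free is at most
$$2^{|B|}(3/4)^{|B\setminus B'|/2}=(\sqrt3)^{|B|}(2/\sqrt3)^{|B'|}.$$
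\end{lemma}

\begin{proof}
Call $e\subseteq B$ an \emph{edge} if $|e|\in\{1,2\}$ and $e\cup S$ is not sum-free. Take a maximal family $e_1,\dots,e_j$ of disjoint edges and let $B':=B\setminus\bigcup_i e_i$. A Schur triple in $B'\cup S$ would have one or two entries outside $S$, and these would form an edge inside $B'$. So $B'\cup S$ is sum-free. Each $I$ being counted contains no $e_i$. The proportion of subsets of $B$ with this property is at most $(3/4)^j$, and $j\geq|B\setminus B'|/2$.
\end{proof}

\begin{lemma}\label{deficit}
Let $S\subseteq V\subseteq G$ with $S$ sum-free. Suppose that all sum-free subsets of $V$ have size at most $b$, and that those containing $S$ have size at most $b-s$. Then at most $2^{b+o(n)}(3/4)^{s/2}$ sum-free subsets of $V$ contain $S$.
\end{lemma}

\begin{proof}
Fix a container $B\cup C$ and apply Lemma~\ref{link} to $B\cap V$ and $S$. We have $|B\cap V|\leq b$ and $|B'|\leq b-s$. So for the sets $A$ in question there are at most $2^b(3/4)^{s/2}$ choices of $A\cap B$, and $2^{o(n)}$ choices of $A\cap C$. Now sum over the containers.
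\end{proof}

\subsection{Structural results for sum-free sets}
The following two results cover the groups for which $\mu(G)/n$ is bounded away from $1/3$.

\begin{theorem}[{\cite[Lemma 5.6]{GR}}]\label{structI}
Let $G$ be type I$(p)$, with $p=3k+2$. If $A\subseteq G$ is sum-free and $|A|>\big(\frac13+\frac1{3(p+1)}\big)n$, then some homomorphism $G\to\Z_p$ maps $A$ into $\{k+1,\dots,2k+1\}$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 3.1]{BPR}}]\label{structIII}
Let $G$ be type III, with $m=6k+1$. If $A\subseteq G$ is sum-free and $|A|>\mu(G)-\min\{10^{-23},\frac1{6m}\}\,n$, then some homomorphism $G\to\Z_m$ maps $A$ into $\{2k,\dots,4k+1\}$.
\end{theorem}

Their ranges shrink as $p$ and $m$ grow, and neither applies to type II groups. The next lemma fills this gap. The method of bounding a large Fourier coefficient using the densities of the layers comes from~\cite{GR}; stronger conclusions are known for groups of prime order~\cite{DL,Lev}.

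\begin{lemma}\label{fourier}
There is an $\eta>0$ such that, if $\gcd(n,10)=1$ and $A\subseteq G$ is a sum-free set with $\big||A|/n-1/3\big|\leq\eta$, then $A\subseteq U_\chi$ for some $\chi$.
\end{lemma}

\begin{proof}
Let $\alpha:=|A|/n$. As $A$ is sum-free, $\sum_\chi\widehat A(\chi)|\widehat A(\chi)|^2=0$, while $\sum_{\chi\neq0}|\widehat A(\chi)|^2=\alpha(1-\alpha)$ by Parseval's identity. Hence some $\chi\neq0$ has
$$\rho:=-\operatorname{Re}\widehat A(\chi)\geq\frac{\alpha^2}{1-\alpha}\geq\frac16-O(\eta).$$
Suppose that some $a\in A$ lies outside $U_\chi$. Replacing $\chi$ by $-\chi$ if needed, we have $\chi(a)=\theta=l/q\in[0,1/4]$. We will show that $\rho\leq0.1666+O(\eta)$, which is a contradiction for small $\eta$. The sets $A$ and $A+a$ are disjoint, so the densities $\alpha_i:=|A\cap H_i|/h$ satisfy
\begin{equation}\label{shift}
\alpha_i+\alpha_{i+l}\leq1\qquad\text{for all }i.
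\end{equation}

If $q=3$ then $l=0$, so $\alpha_1,\alpha_2\leq1/2$. With Lemma~\ref{fourfifths} this gives $\alpha_1+\alpha_2\leq4/5$, and so $\rho\leq(\alpha_1+\alpha_2)/6\leq2/15$. We may therefore assume that $q\geq7$. Set $\kappa:=1/(q\sin(\pi/q))$; this decreases with $q$ and is less than $0.33$. A sum of $j$ distinct $q$th roots of unity has largest modulus when the roots are consecutive, and this modulus is $q\kappa\sin(\pi j/q)$.

\smallskip\noindent\textbf{Case 1:} $\theta\leq1/6$. Let $E:=A\cup(A+a)$. Choose a uniformly random element of each layer, and let $J$ be the set of layers whose chosen element is in $E$. By concavity,
$$|\widehat E(\chi)|\leq\kappa\,\mathbb E\sin(\pi|J|/q)\leq\kappa\sin(2\pi\alpha).$$
Also $|\widehat E(\chi)|=2\cos(\pi\theta)|\widehat A(\chi)|\geq\sqrt3\rho$. Thus $\rho\leq\kappa/2+O(\eta)\leq0.165+O(\eta)$.

\smallskip\noindent\textbf{Case 2:} $1/6<\theta\leq1/4$. This forces $q\geq9$. Set $\lambda:=-\cos3\pi\theta$ and $w(x):=\cos2\pi x+\lambda$, and write $x_i:=i/q-1/2$ for $0\leq i<q$. Then
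$$\rho+\lambda\alpha=\frac1q\sum_i\alpha_iw(x_i).$$
On $[-1/2,1/2]$ the function $w$ is non-negative exactly when $|x|\leq3\theta/2$. The points $x_i$ in $[-3\theta/2,3\theta/2)$ split into $l$ triples $x-\theta,x,x+\theta$ with $x\in[-\theta/2,\theta/2)$. For such an $x$,
$$w(x)-w(x-\theta)-w(x+\theta)=(1-2\cos2\pi\theta)\cos2\pi x-\lambda\geq(1-2\cos2\pi\theta)\cos\pi\theta-\lambda=0.$$
So by (\ref{shift}) each triple contributes at most $w(x)$ to the sum. It follows that $\rho+\lambda\alpha\leq\kappa\sin\pi\theta+\lambda\theta$, that is,
$$\rho\leq F(\theta)+O(\eta),\qquad\text{where }F(y):=\kappa\sin\pi y+(1/3-y)\cos3\pi y.$$
On $[1/6,1/4]$ we have $\cos3\pi y\leq0$ and $\sin3\pi y\geq\sin\pi y$, so
$$F''(y)=6\pi\sin3\pi y-\kappa\pi^2\sin\pi y-9\pi^2(1/3-y)\cos3\pi y>0.$$
It is therefore enough to check endpoints. We have $F(1/6)=\kappa/2<0.165$. If $q\geq31$ then $\kappa<0.3189$ and $F(1/4)=(\kappa-1/12)/\sqrt2<0.1666$. If $9\leq q\leq29$ then $\kappa<0.325$ and $\theta\leq(q-1)/(4q)\leq7/29$, and $F(7/29)<0.165$. In both cases $F(\theta)<0.1666$.
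\end{proof}

\begin{proposition}\label{stability}
There is a $\delta\in(0,10^{-3})$ such that, for every $G$, each sum-free set $A\subseteq G$ with $|A|\geq\mu(G)-\delta n$ lies in $U_\chi$ for some $\chi$.
\end{proposition}

\begin{proof}
Take $\eta$ from Lemma~\ref{fourier}, set $M:=\max\{5,1/\eta\}$, and let $\delta$ be sufficiently small in terms of $M$. Use Theorem~\ref{structI} if $G$ is type I$(p)$ with $p\leq M$, and Theorem~\ref{structIII} if $G$ is type III with $m\leq M$. For every other group $\gcd(n,10)=1$, and $|\mu(G)/n-1/3|\leq\eta/3$ by (\ref{mu}), so Lemma~\ref{fourier} applies.
\end{proof}

\section{Sets with small sumset}\label{sec:sumset}
For an abelian group $H$ of order $h$, define
$$\Psi(H):=\sum_{X,Y\subseteq H}w(X,Y),\qquad\text{where }w(X,Y):=2^{-|X+(X\cup Y)|-|Y+(X\cup Y)|}.$$
Sums of this kind occur in~\cite{BPR} and in Green's work on random Cayley graphs~\cite{Gclique}. Our aim in this section is the following estimate.

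\begin{proposition}\label{psi}
If $\gcd(h,6)=1$ and $h\to\infty$, then $\Psi(H)=(2+o(1))\Phi(h)$. All but $o(\Phi(h))$ of the sum comes from pairs in which one set is empty and the other has size between $\log h-2\log\log h$ and $\log h$.
\end{proposition}

\subsection{A rough bound}
Call a set $X$ \emph{flat} if it is empty or $X+X$ is a coset of a subgroup. If $X\neq\emptyset$ is flat, then the smallest coset $Q$ containing $X$ has size $|X+X|$. Consequently,
\begin{equation}\label{flat}
\text{the flat sets with a given $Q$ contribute at most $1$ to }\textstyle\sum_X2^{-|X+X|}.
\end{equation}

\begin{lemma}\label{rough}
There are $\beta\in(0,1)$ and $C_1>0$ such that the following holds. If $V$ is a set of at most $N$ elements in an abelian group of odd order, where $N\geq2$, then
$$\sum_{X\subseteq V\text{ not flat}}2^{-(1-\beta)|X+X|}\leq2^{C_1\log^2N}\qquad\text{and}\qquad\sum_{X\subseteq V}2^{-|X+X|}\leq2^{C_1\log^2N}.$$
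\end{lemma}

The proof encodes $X$ using a subset of size about $\sqrt{|X+X|}$, an idea that appears in the container theorem of Campos~\cite{Cam}. It also uses the following claim, whose proof includes an argument of Fournier~\cite{Fou}.

\begin{claim}\label{random}
There is a $\beta_0\in(0,1)$ such that every set $D$ of size $M$ in an abelian group of odd order has $O(2^{(1-\beta_0)M})$ non-flat subsets $X$ with $|X+X|\leq1.005M$.
\end{claim}

\begin{proof}
Let $R_X(g)$ count the pairs $(x,y)\in X^2$ with $x+y=g$, and set $\zeta:=10^{-4}$. For fixed $g$ the sets $\{x,g-x\}$ partition the group, and only one of them is a singleton. By Hoeffding's inequality and a union bound over $g\in D+D$, all but $O(2^{(1-\beta_0)M})$ sets $X\subseteq D$ satisfy
$$|X|\geq(1/2-\zeta)M\qquad\text{and}\qquad|R_X(g)-R_D(g)/4|\leq\zeta M\ \text{ for all }g.$$
We show that any such $X$ with $s:=|X+X|\leq1.005M$ is flat. By the Cauchy--Schwarz inequality,
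$$(1/4-\zeta)M^2\leq\sum_{g\in X+X}R_X(g)\leq\frac14\Big(s\sum_gR_D(g)^2\Big)^{1/2}+\zeta Ms,$$
whence $\sum_gR_D(g)^2\geq0.99M^3$.

Put $\phi(g):=|D\cap(D+g)|/M$. Then $\sum_g\phi(g)=M$ and $\sum_g\phi(g)^2=M^{-2}\sum_gR_D(g)^2\geq0.99M$. Let $P:=\{g:\phi(g)\geq0.9\}$. We have $\sum_{g\notin P}\phi(g)\leq10\sum_g\phi(g)(1-\phi(g))\leq0.1M$, so $|P|\geq\sum_{g\in P}\phi(g)\geq0.9M$. As $1-\phi$ is subadditive, $\phi\geq0.8$ on $K:=P+P$. Thus $|K|\leq1.25M<\frac32|P|$. Since $0\in P$, Lemma~\ref{kneser}(i) shows that $K$ is a subgroup containing $P$. Summing over its cosets $Q$ gives
$$\sum_Q|D\cap Q|^2=M\sum_{g\in K}\phi(g)\geq0.9M^2,$$
so some coset $Q$ has $|D\cap Q|\geq0.9M$.

Every $g\in Q+Q$ has $R_D(g)\geq1.8M-1.25M$, and therefore lies in $X+X$. If there were an $x\in X\setminus Q$, then $x+(X\cap Q)$ would be disjoint from $Q+Q$, giving $s\geq0.9M+0.39M$. Hence $X\subseteq Q$ and $X+X=Q+Q$.
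\end{proof}

\begin{proof}[Proof of Lemma~\ref{rough}]
Set $\eps:=\beta_0/2$ and consider $X\subseteq V$ with $|X+X|=s\geq1$. Start with a singleton $F\subseteq X$. While some $x\in X$ has $|(x+F)\setminus(F+F)|>\eps|F|$, add one such $x$ to $F$. At the end $\eps\binom{|F|}2\leq|F+F|\leq s$, so there are $N^{O(\sqrt s)}$ possibilities for $F$. Moreover,
$$X\subseteq D:=\{g:|(g+F)\setminus(F+F)|\leq\eps|F|\}.$$
Counting the pairs $(g,x)\in D\times F$ with $g+x\in F+F$ shows that $|D|\leq s/(1-\eps)$. If $|D|\geq s/1.005$ we apply Claim~\ref{random}, and otherwise we count all subsets of $D$. Either way, each $F$ accounts for $O(2^{(1-3\beta)s})$ non-flat sets $X$, for an absolute $\beta>0$. As $N^{O(\sqrt s)}\leq2^{\beta s+O(\log^2N)}$, summing over $s$ gives the first inequality.

If $X\subseteq V$ is flat and non-empty, then its coset $Q$ has size at most $N^2$. So $Q$ is the smallest coset containing some set of at most $1+2\log N$ elements of $V$. The second inequality now follows from the first and (\ref{flat}).
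\end{proof}

\subsection{Proof of Proposition~\ref{psi}}
Set $L:=\log h$. We have $h^j2^{-j^2/2}\leq2^{L^2/2}$ for all $j$. Together with the term $j=\lfloor L\rfloor$, this shows that $\Phi(h)=2^{(1/2+o(1))L^2}$. The ratio of the $j$th term of $\Phi(h)$ to the previous one is $h/(j2^j)$, so
\begin{equation}\label{window}
\text{the terms with $j\notin[L-2\log L,\,L]$ sum to $o(\Phi(h))$.}
\end{equation}

Call $T\subseteq H$ \emph{$3$-Sidon} if distinct multisets of three elements of $T$ have distinct sums. The same then holds for multisets of two elements. For each non-empty $Z\subseteq H$, fix a maximal $3$-Sidon subset $T$ of $Z$ and write $k:=|T|$. By maximality, for each $x\in Z$ there is an $a\in\{1,2,3\}$ such that $ax$ plus a sum of $3-a$ elements of $T$ lies in $T+T+T$. As $\gcd(h,6)=1$, this places $Z$ in a set $V(T)$ that depends only on $T$ and has size at most $3k^5$.

Let $C_0:=2C_1/\beta$. The pair $(\emptyset,\emptyset)$ has weight $1$. We divide the other pairs $(X,Y)$ into four classes according to $Z:=X\cup Y$.
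\begin{enumerate}[label=\textbf{Class \arabic*:},leftmargin=*,itemsep=0pt]
\item $|Z|\geq C_0L^2$.
\item $|Z|<C_0L^2$ and $k\leq L/4$.
\item $|Z|<C_0L^2$, $k>L/4$ and $Z\neq T$.
\item $|Z|<C_0L^2$, $k>L/4$ and $Z=T$.
\end{enumerate}

\begin{claim}
Classes 1 and 2 contribute $o(\Phi(h))$.
\end{claim}

\begin{proof}
Note that $w(X,Y)\leq2^{-|X+X|}2^{-|Y+Y|}$. A subgroup of $H$ of order at most $\sqrt h$ is generated by at most $\frac12\log_5h$ elements, and by duality at least half of all subgroups have order at most $\sqrt h$. So $H$ contains at most $2h\cdot2^{L^2/(2\log5)}$ cosets. By (\ref{flat}), the pairs in which both sets are flat contribute $O(h^22^{L^2/\log5})=o(\Phi(h))$.

If $X$ is not flat then it is non-empty, so $|X+Z|\geq\beta|Z|+(1-\beta)|X+X|$; likewise for $Y$. By Lemma~\ref{rough} with $V=H$, the rest of Class 1 contributes at most $2\cdot2^{-\beta C_0L^2}2^{2C_1L^2}=2$.

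In Class 2 there are at most $h^{L/4}$ choices for $T$. By Lemma~\ref{rough} with $V=V(T)$, each of them contributes at most $2^{O(\log^2L)}$. The total is at most $2^{(1/4+o(1))L^2}$.
\end{proof}

For the other two classes we need a finer bound. The sets $X+Z$ and $Y+Z$ have union $Z+Z$ and both contain $X+Y$, so
\begin{equation}\label{finer}
w(X,Y)\leq2^{-|Z+Z|-|X+Y|},
\end{equation}
with equality if $X$ or $Y$ is empty. Also, for a $3$-Sidon set $T$ of size $k\to\infty$,
\begin{equation}\label{two}
\sum_{X\cup Y=T}2^{-|X+Y|}=2+o(1).
\end{equation}
Indeed, $(T,\emptyset)$ and $(\emptyset,T)$ each contribute $1$. For $y\geq1$ there are at most $(2k)^y$ pairs with $|X|\geq|Y|=y$, and each has $|X+Y|\geq|X||Y|/2\geq ky/4$.

\begin{claim}
Class 3 contributes $o(\Phi(h))$.
\end{claim}

\begin{proof}
Let $j:=|Z\setminus T|\geq1$. We first show that
\begin{equation}\label{expand}
|Z+Z|\geq\binom{k+1}2+\Omega(jk^{1/3}).
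\end{equation}
If $x\notin T$ then $|(x+T)\cap(T+T)|\leq1$. To see this, suppose that $x+t=a+b$ and $x+t'=a'+b'$, where $t,t',a,b,a',b'\in T$ and $t\neq t'$. Then $a+b+t'=a'+b'+t$, so $t\in\{a,b\}$ and $x\in T$. Also, two translates of $T$ by different elements share at most one point. Thus for $j\leq k$,
$$|Z+Z|\geq\binom{k+1}2+j(k-1)-\binom j2\geq\binom{k+1}2+\frac{j(k-1)}2.$$
If $j>k$, the same calculation with $k$ elements of $Z\setminus T$ gives $|Z+Z|\geq k^2$. Writing $|Z+Z|=K|Z|$, Lemma~\ref{kneser}(ii) yields
$$k^3/6\leq|T+T+T|\leq K^3|Z|\leq16C_0K^3k^2,$$
so $K=\Omega(k^{1/3})$. Since $|Z+Z|\geq\frac34k^2+\frac14Kj$, we again obtain (\ref{expand}).

Given $T$ and $j$, there are at most $(9k^5)^j$ choices for $(X\setminus T,Y\setminus T)$. We use $|X+Y|\geq|(X\cap T)+(Y\cap T)|$ in (\ref{finer}), and sum over $(X\cap T,Y\cap T)$ using (\ref{two}). The class contributes at most
$$3\sum_{k>L/4}\frac{h^k}{k!}\,2^{-\binom{k+1}2}\sum_{j\geq1}\Big(9k^5\,2^{-\Omega(k^{1/3})}\Big)^j=o(\Phi(h)),$$
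as required.
\end{proof}

Finally, by (\ref{finer}) and (\ref{two}), each set $T$ in Class 4 contributes $(2+o(1))2^{-\binom{k+1}2}$, and the main term comes from $(T,\emptyset)$ and $(\emptyset,T)$. Choose $k$ elements of $H$ independently and uniformly at random. Each of the at most $k^6$ non-trivial equations between two sums of three of them has a coefficient in $\{\pm1,\pm2,\pm3\}$, and so holds with probability $1/h$. Hence, uniformly for $k<C_0L^2$, there are $(1-o(1))h^k/k!$ sets of size $k$ that are $3$-Sidon. Together with (\ref{window}), this proves both assertions. \qed

\section{Proof of Theorem~\ref{general}}\label{sec:general}

\subsection{Sum-free subsets of \texorpdfstring{$U_\chi$}{U}}
For $a,b\in\Z$ and $y\in H$, the bijections $(i,x)\mapsto(i,\pm x+(ai+b)y)$ show that
$$g_d(H,u)=g_d\big(H,\pm u+(ad+3b)y\big).$$
Changing $v$ alters $qv$ by $qy$ for some $y\in H$, and $q\equiv d\pmod3$ in (\ref{cdef}). So $c_\chi$ is independent of $v$, and $c_\chi=c_{-\chi}$. We abbreviate
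$$\tau_d:=g_d(H,u)\,2^{-(4d/3+1)h},$$
where $u=qv$ whenever a character is given.

Fix $\chi\neq0$ and let $A\subseteq U_\chi$ be sum-free. We call $A$ \emph{central} if $\chi(A)\subseteq(1/3,2/3)$. Counting layers, there are exactly $2^{n/3+(2r/3-1)h}$ central sets. If $A$ is not central, write $\min_{a\in A}\|\chi(a)\|=\ell/q$ and call $d:=q-3\ell$ the \emph{depth} of $A$. The possible depths are the integers $0\leq d<q/4$ with $d\equiv r\pmod3$.

\begin{lemma}\label{depth}
For each possible depth $d$, exactly $2^{n/3}\tau_d$ sum-free subsets of $U_\chi$ have depth $d$. Each of them has at most $(n-dh)/3$ elements, of which at most $2(d+1)h$ lie outside $B_\chi$. In particular, every sum-free subset of $U_\chi$ has size at most $|B_\chi|$.
\end{lemma}

\begin{proof}
Let $\ell:=(q-d)/3$, $V:=H_\ell\cup\dots\cup H_{q-\ell}$ and $P:=H_\ell\cup\dots\cup H_{\ell+d}$. Since $\ell+d=q-2\ell<q/2$, the sets $P$ and $-P$ are disjoint subsets of $V$. Together they cover $V\setminus B_\chi$.

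Suppose that $x+y=z$ in $V$. The layers of $x,y,-z$ have indices in $[\ell,q-\ell]$ with sum $q$ or $2q$. In the first case $x,y,-z\in P$, and in the second $-x,-y,z\in P$. Hence $A\subseteq V$ is sum-free if and only if $X:=A\cap P$ and $Y:=(-A)\cap P$ satisfy $0\notin X+Y+(X\cup Y)$. It has depth $d$ if and only if $X\cup Y$ meets $H_\ell$.

Identify $(i,x)\in\{0,\dots,d\}\times H$ with $(\ell+i)v-x\in P$. Three elements of $P$ sum to zero exactly when the corresponding points sum to $(d,qv)$. So there are $g_d(H,qv)$ choices for $(X,Y)$. The remaining $|V|-2|P|=n/3-(4d/3+1)h$ elements of $V$ are unrestricted, which gives the count.

If $a\in(X\cup Y)\cap H_\ell$, then $x\mapsto-a-x$ is a bijection of $P$ that maps $X$ into $P\setminus Y$. So $|X|+|Y|\leq|P|$ and $|A|\leq|V|-|P|=(n-dh)/3$. The last assertion follows from (\ref{Bsize}), since $d\geq r$ and central sets lie in $B_\chi$.
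\end{proof}

The number $\tau_d$ does not depend on $q$, so we are free to estimate it in the smallest group in which depth $d$ occurs.

\begin{lemma}\label{decay}
There is a $\gamma\in(0,1)$ such that the following holds for every abelian group $H$ of order $h$, every $u\in H$ and every $d\geq0$. Let $r$ be the residue of $d$ modulo $3$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $d\geq2$ then $\tau_d=O(2^{\sigma_rh-\gamma dh})$.
\item If $d\leq1$ then $\tau_d=O(2^{\sigma_rh+h/100})$.
\item If $h$ is odd, then $O(2^{h-\gamma h})$ of the pairs counted by $g_0(H,u)$ have both sets non-empty.
\item $\tau_1=2^{-h/3}(\Psi(H)-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $q':=4d+3$ and $G':=(\Z\times H)/\langle(q',-u)\rangle$, a group of order $n':=q'h$. The character $\chi'(i,x):=i/q'$ has kernel $H$, and $v':=(1,0)$ satisfies $q'v'=u$. By Lemma~\ref{depth}, $U_{\chi'}$ has exactly $2^{n'/3}\tau_d=g_d(H,u)$ sum-free subsets of depth $d$. As $d$ is the largest possible depth in $G'$, these are the sum-free subsets that contain one of the $2h$ elements $a$ with $\|\chi'(a)\|=(d+1)/q'$.

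By Lemma~\ref{depth}, we may apply Lemma~\ref{deficit} in $G'$ with $V=U_{\chi'}$, $S=\{a\}$, $b=n'/3+\sigma_rh$ and $s=(d/3+\sigma_r)h=\lfloor(d+1)/3\rfloor h$. This gives
$$\tau_d\leq2h\cdot2^{\sigma_rh+o(n')}(3/4)^{s/2}.$$
If $d\geq2$ then $s\geq dh/4$ and $n'\leq6dh$, while if $d\leq1$ then $n'\leq7h$. So (i) and (ii) hold for large $n'$. The finitely many other cases are absorbed by the implied constants.

For (iii), take $d=0$ and let $S$ consist of one element from each of the two layers of $U_{\chi'}$. There are at most $h^2$ such sum-free sets $S$. By Lemma~\ref{fourfifths}, Lemma~\ref{deficit} applies to each with $b=h$ and $s=h/5$.

For (iv), let $X_i,Y_i\subseteq H$ be the parts of $X,Y$ with first coordinate $i$. The condition $(1,u)\notin X+Y+(X\cup Y)$ says precisely that $u-Y_1$ avoids $X_0+(X_0\cup Y_0)$ and that $u-X_1$ avoids $Y_0+(X_0\cup Y_0)$. So each $(X_0,Y_0)\neq(\emptyset,\emptyset)$ extends in exactly $2^{2h}w(X_0,Y_0)$ ways.
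\end{proof}

Exactly $2(2^h-1)$ of the pairs counted by $g_0(H,u)$ have one set empty. Thus Lemma~\ref{decay} gives
\begin{equation}\label{cvalues}
c_\chi=\begin{cases}
2+O(2^{-\gamma h})&\text{if $r=0$ and $h$ is odd,}\\
2^{-h/3}\big(\Psi(H)+O(2^{-\gamma h})\big)&\text{if $r=1$,}\\
2^{h/3}\big(1+O(2^{-\gamma h})\big)&\text{if $r=2$,}
\end{cases}
\end{equation}
and, for every $\chi\neq0$,
\begin{equation}\label{ccrude}
2^{|B_\chi|}\leq2^{n/3}c_\chi=O\big(2^{|B_\chi|+h/100}\big).
\end{equation}
From now on we write $\Sigma:=2^{n/3}\sum_{\{\chi,-\chi\}}c_\chi$. By (\ref{mu}), (\ref{Bsize}) and (\ref{ccrude}), $\Sigma\geq2^{\mu(G)}$.

\subsection{Upper bound}
By Lemma~\ref{depth}, the set $U_\chi=U_{-\chi}$ has at most $2^{n/3}c_\chi$ sum-free subsets. So the next claim gives $f(G)\leq(1+o(1))\Sigma$.

\begin{claim}\label{global}
For large $n$, all but at most $2^{\mu(G)-\Omega(n)}$ sum-free subsets of $G$ lie in $U_\chi$ for some $\chi$.
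\end{claim}

\begin{proof}
By Lemma~\ref{containers} it suffices to count the exceptions in a single container $B\cup C$. Take $\delta$ from Proposition~\ref{stability}. We may assume that $|B|\geq\mu(G)-\delta n/2$, since otherwise we can count all subsets of the container. Let
$$\mathcal X:=\{\chi\neq0:|B\setminus U_\chi|\leq\delta n/2\}.$$

We first bound $|\mathcal X|$. If $\chi\in\mathcal X$ then $|B\cap U_\chi|\geq n/4$. At most $q/16$ integers $i$ satisfy $0<4i-q\leq q/16$, so at most $n/8$ elements $x$ have $1/4<\|\chi(x)\|\leq1/4+1/64$. Therefore
$$-\operatorname{Re}\widehat B(\chi)\geq\tfrac18\sin(\pi/32)-\delta/2>1/100,$$
and Parseval's identity gives $|\mathcal X|\leq10^4$.

Each exception $A\subseteq B\cup C$ has a subset $S$ of size at most $10^4$ with $S\not\subseteq U_\chi$ for all $\chi\in\mathcal X$. Fix $S$, for which there are $n^{O(1)}$ choices, and take $B'$ from Lemma~\ref{link}. Suppose that $|B\setminus B'|\leq\delta n/2$. Then Proposition~\ref{stability} gives a character $\chi$ with $B'\cup S\subseteq U_\chi$. But this $\chi$ belongs to $\mathcal X$, contrary to the choice of $S$. So $|B\setminus B'|>\delta n/2$, and there are at most $2^{\mu(G)}(3/4)^{\delta n/4}$ choices for $A\cap B$. There are $2^{o(n)}$ choices for $A\cap C$, and the claim follows.
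\end{proof}

\subsection{Lower bound}
Suppose first that $n$ is even. Characters of order at least $3$ have $|B_\chi|\leq2n/5$, so (\ref{cvalues}) and (\ref{ccrude}) give
\begin{equation}\label{even}
\Sigma=(1+o(1))N_2\,2^{n/2}.
\end{equation}
The $N_2$ sets $B_\chi$ with $q=2$ have size $n/2$, and any two share $n/4$ elements. Hence $f(G)\geq N_22^{n/2}-n^22^{n/4}=(1-o(1))\Sigma$.

Now let $n$ be odd and set $\eps:=10^{-4}$. Call a sum-free subset of $U_\chi$ \emph{$\chi$-good} if it has at most $\eps n$ elements outside $B_\chi$, or at most $\eps n$ elements outside $B_{-\chi}$.

\begin{claim}\label{good}
Uniformly in $\chi\neq0$, there are at least $(1-o(1))2^{n/3}c_\chi-2^{\mu(G)-\Omega(n)}$ sets that are $\chi$-good.
\end{claim}

\begin{proof}
We go through the terms of $2^{n/3}c_\chi$. Central sets are good. If $2(d+1)h\leq\eps n$, then $d<q/4$ and all $2^{n/3}\tau_d$ sets of depth $d$ are good by Lemma~\ref{depth}. By Lemma~\ref{decay}(i) and (\ref{Bsize}), the terms with $d\geq2$ and $2(d+1)h>\eps n$ total at most $2^{\mu(G)-\Omega(n)}$.

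This leaves at most one term, for which $d\leq1$ and $h>\eps n/4$. As $q$ is odd, $d$ is a possible depth. If $d=0$ then $\mu(G)\geq n/3$, and by Lemma~\ref{decay}(iii) all but $O(2^{n/3-\gamma h})$ sets of depth $0$ lie in $B_\chi$ or in $B_{-\chi}$. If $d=1$ and $G$ is not type III, then $\mu(G)\geq n/3$ and the whole term is $O(2^{n/3-h/4})$ by Lemma~\ref{decay}(ii). Finally, let $d=1$ and let $G$ be type III. In the notation of the proof of Lemma~\ref{decay}(iv), a set of depth $1$ has $|X_0|+|Y_0|$ elements outside $B_\chi$. By Proposition~\ref{psi}, this is at most $\log h$ for all but an $o(1)$ proportion of these sets.
\end{proof}

\begin{claim}\label{overlap}
If $\chi,\psi\neq0$ and $\psi\neq\pm\chi$, then at most $2^{\mu(G)-\Omega(n)}$ sets are both $\chi$-good and $\psi$-good.
\end{claim}

\begin{proof}
As $n$ is odd, $2/7\leq|B_\psi|/n\leq2/5$. Summing a geometric progression gives
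$$|\widehat{B_\psi}(\psi)|\geq\sin(2\pi/7)/\pi>0.24.$$
On the other hand, $\widehat{B_\chi}(\psi)=0$ unless $\psi=j\chi$ with $2\leq j\leq q-2$, where $q$ is the order of $\chi$. In that case $q\geq5$ and $|\widehat{B_\chi}(\psi)|\leq1/(q\sin(2\pi/q))<0.22$. Thus $|B_\chi\triangle B_\psi|\geq n/50$, and so $|B_\chi\cap B_\psi|\leq\mu(G)-n/100$.

A set that is good for both characters has at most $2\eps n$ elements outside one of the four sets $B_{\pm\chi}\cap B_{\pm\psi}$. Since $\sum_{i\leq2\eps n}\binom ni\leq2^{n/200}$, there are at most $4\cdot2^{\mu(G)-n/200}$ such sets.
\end{proof}

There are only $n$ characters, so inclusion--exclusion and Claims~\ref{good} and~\ref{overlap} give
$$f(G)\geq(1-o(1))\Sigma-n^2\,2^{\mu(G)-\Omega(n)}=(1-o(1))\Sigma.$$
This completes the proof of Theorem~\ref{general}. \qed

\section{Proofs of Theorems~\ref{explicit} and~\ref{typical}}\label{sec:explicit}

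\subsection{Proof of Theorem~\ref{explicit}}
By Theorem~\ref{general}, and since finitely many groups affect only the implied constants, it suffices to prove both statements with $\Sigma$ in place of $f(G)$. In view of (\ref{even}), we may assume that $n$ is odd.

Set $t:=n/m$. A character of order $q$ has $h=at$, where $a:=m/q$ is a positive integer. Call it \emph{dominant} if $|B_\chi|=\mu(G)$. For the three types of group this means $q=p$, $3\mid q$ and $q=m$ respectively. By (\ref{cvalues}), (\ref{ccrude}) and Proposition~\ref{psi}, the dominant characters contribute $\Theta(W(G)2^{\mu(G)})$ to $\Sigma$, and they contribute $(1+o(1))W(G)2^{\mu(G)}$ as $t\to\infty$. The following claim therefore finishes the proof.

\begin{claim}\label{minor}
The other characters contribute $O\big(2^{-t/6}\,W(G)\,2^{\mu(G)}\big)$ to $\Sigma$.
\end{claim}

\begin{proof}
By (\ref{cvalues}) and (\ref{ccrude}), $c_\chi$ is $O(1)$, $O(2^{-h/4})$ or $O(2^{h/3})$ when $r$ is $0$, $1$ or $2$ respectively.

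\smallskip\noindent\textbf{Case 1:} $G$ is type I$(p)$. Here $W(G)\geq p/3$. Put $h_0:=n/p\geq t$. The characters with $r\neq2$ contribute
$$O(n2^{n/3})=O\big(p\,h_0\,2^{-h_0/3}\,2^{\mu(G)}\big).$$
If $r=2$ and $q\neq p$, then $q$ has a prime factor congruent to $2$ modulo $3$, so $q>p$. Thus $j:=m/p-m/q$ is a positive integer, which determines $q$, and $h=h_0-jt$. Since $G\cong\Z_m\times K$ with $|K|=t$, we have $N_q\leq qt=(1+j/a)pt\leq(1+j)pt$. These characters therefore contribute
$$O\Big(p\,2^{\mu(G)}\sum_{j\geq1}(1+j)\,t\,2^{-jt/3}\Big).$$
Both contributions are $O(2^{-t/6}p\,2^{\mu(G)})$.

\smallskip\noindent\textbf{Case 2:} $G$ is type II. Here $W(G)\geq2n/3$. Every character under consideration has $r=1$, so the contribution is $O(n2^{n/3-t/4})$.

\smallskip\noindent\textbf{Case 3:} $G$ is type III. In each Sylow subgroup the elements of non-maximal order form a proper subgroup, so $N_q\leq N_m\leq W(G)$ for all $q$. Every non-zero character has $r=1$, so the contribution is
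$$O\Big(N_m\sum_{a\geq2}2^{n/3-at/4}\Big)=O\big(N_m\,2^{\mu(G)-t/6}\big),$$
as required.
\end{proof}

\subsection{Proof of Theorem~\ref{typical}}
Let $t\to\infty$. By Claims~\ref{global} and~\ref{minor} (or the proof of (\ref{even}), if $n$ is even), all but $o(\Sigma)$ sum-free sets lie in $U_\chi$ for a dominant character $\chi$. Fix such a $\chi$. By Lemmas~\ref{depth} and~\ref{decay}(i), only $o(2^{n/3}c_\chi)$ sum-free subsets of $U_\chi$ have depth at least $2$.

If $G$ is type I, the remaining sets are central. If $G$ is type II, then by Lemma~\ref{decay}(iii) all but $o(2^{n/3}c_\chi)$ of them lie in $B_\chi$ or in $B_{-\chi}$.

If $G$ is type III, the remaining sets $A$ are central or have depth $1$. By Proposition~\ref{psi} and the proof of Lemma~\ref{decay}(iv), all but $o(2^{n/3}c_\chi)$ of them miss one of $H_\ell$ and $H_{-\ell}$ and meet the other in a set $X$ of size $(1+o(1))\log t$. After replacing $\chi$ by $-\chi$ if needed, $X\subseteq H_\ell$ and $A\setminus X\subseteq B_\chi\setminus(X+X)$.

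Summing over $\chi$, we have discarded $o(\Sigma)=o(f(G))$ sets. \qed

\section{Concluding remarks and open problems}\label{sec:con}

\subsection{Maximal sum-free sets}
Theorem~\ref{typical} implies that, when $n/m$ is large, $2^{O(\log^2n)}$ maximal sum-free sets suffice to cover almost all sum-free subsets of $G$. Our arguments do not determine $\fm(G)$. For that problem a container cannot be discarded just because its size is $\mu(G)-\delta n$, so Proposition~\ref{stability} is not enough. We refer to~\cite{BGLY,HT,HT2,LS} for results and conjectures on $\fm(G)$.

\subsection{Distinct sum-free sets}
Let $f^\star(G)$ count the subsets of $G$ containing no Schur triple with three distinct entries. Hassler and Treglown~\cite{HT} noted that $f^\star(G)/f(G)$ lies between $1$ and $2^{o(n)}$. If $X+X$ is replaced by the set of sums of two distinct elements, then the terms of $\Phi(h)$ turn into those of $\Phi(2h)$. This suggests that the ratio can be unbounded but is never very large.

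\begin{question}
Is $f^\star(G)=O(n\,f(G))$ for all finite abelian groups $G$?
\end{question}

\subsection{Sum-free sets of a given size}
For type I$(p)$ groups with $p$ fixed, Alon, Balogh, Morris and Samotij~\cite{ABMS} counted the sum-free sets of each size $k\geq C_p\sqrt{n\log n}$. A version of Proposition~\ref{psi} with the base $2$ replaced by a number close to $1$ would be a natural first step towards the following question.

\begin{question}
What is the asymptotic number of sum-free sets of size $k$ in a type III group, when $k$ is much larger than $\sqrt{n\log n}$?
\end{question}

\end{document}
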